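\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PV}{\operatorname{PV}\!}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Singularities and smoothness for the fractional $p$-Laplacian]{Degenerate internal nonlinearity: singularities and smoothness for the fractional $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how regular fractional $p$-harmonic functions are when $2<p<2/(1-s)$, the range in which the equation is degenerate elliptic of positive order. We construct solutions that are not $C^{1,1}$, in every dimension, and we prove gradient H\"older estimates that are stable as $s\to1$. In dimensions one and two, and in any dimension for $p$ large or close to $2$, the optimal exponent tends to $1/(p-1)$. If $p$ is an even integer, every solution is shown to be smooth outside a closed set of Hausdorff dimension less than $n$. This set is always empty when the order is small, and it can contain a piece of a hyperplane when $s$ is close to $1$.
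\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A long range diffusion whose strength depends on the size of the increments of the solution leads to an equation with a nonlinearity under the integral sign. Yu \cite{Y} calls this an internal nonlinearity. He studied
\[
\int \frac{F(u(x+z)+u(x-z)-2u(x))}{|z|^{n+\sigma}}\,dz
\]
for increasing $F$, and obtained H\"older continuous solutions of a Dirichlet problem in $\R^n$. When $F$ is uniformly elliptic and the data are smooth, the theory initiated by Caffarelli and Silvestre \cite{CS} allowed him to show that these solutions are smooth. What lies between the two results? Does degeneracy create singularities, and if so, how strong are they and where can they occur?

In \cite{Y} one has $F'(0)>0$, so short jumps do not see the degeneracy. The essential difficulty appears when $F'(0)=0$. In this paper we take up these questions for the most studied operator with such a nonlinearity, in which $F$ acts on first differences. This is the fractional $p$-Laplacian, and the equation is
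\begin{equation}\label{eq}
\PV\int_{\R^n}\frac{F(u(x+z)-u(x))}{|z|^{n+sp}}\,dz=0,\qquad F(t)=|t|^{p-2}t .
\end{equation}
Solutions are weak solutions that are bounded in $\R^n$. We assume throughout that
\[
0<s<1,\qquad p>2,\qquad \alpha:=sp-(p-2)>0 .
\]
The number $\alpha\in(0,2)$ is the order of the linearized operator at points where $\nabla u\ne0$. At critical points ellipticity is lost.

Equation \eqref{eq} goes back to Ishii and Nakamura \cite{IN}. H\"older estimates are due to Di Castro, Kuusi and Palatucci \cite{DKP}, explicit exponents to Brasco, Lindgren and Schikorra \cite{BLS} and B\"ogelein et al.\ \cite{BDL}, and Lipschitz estimates to Biswas and Topp \cite{BT} and Biswas and Sen \cite{BS}. The closest earlier result is the theorem of Giovagnoli, Jesus and Silvestre \cite{GJS}: in our range, solutions are $C^{1,\gamma_0}$ for some $\gamma_0(n,s,p)>0$. Their exponent is not explicit, and they point out that their constants do not stay bounded as $s\to1$. For subsequent work on $p<2$ and on potential estimates see \cite{Zh,LZ}. To our knowledge, in this range neither a singular solution nor a higher regularity theorem has appeared.

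Our first result is an estimate that survives the limit $s\to1$. Let $\gamma_*(n,p)$ be the supremum of those $\gamma\le1$ for which every entire $p$-harmonic function bounded by $C(1+|x|)^{1+\gamma}$ is affine. It is positive by Ural'tseva's theorem \cite{Ur}.

\begin{thm}\label{A}
Let $0<\gamma<\min\{\frac1{p-1},\gamma_*(n,p)\}$. There are $s_1<1$ and $C$, depending only on $n,p,\gamma$, such that for $s_1<s<1$ every solution in $B_2$ satisfies
\[
\|u\|_{C^{1,\gamma}(B_1)}\le C\Big(\|u\|_{L^\infty(B_2)}+(1-s)^{\frac1{p-1}}\|u\|_{L^\infty(\R^n)}\Big).
\]
\end{thm}

The number $1/(p-1)$ belongs to the inhomogeneous equation $\Delta_pu=1$, so one might expect to be able to remove it. This is impossible, even on the line, where $p$-harmonic functions are affine.

\begin{thm}\label{B}
Let $n\ge1$.
\begin{itemize}
\item[(a)] For every $s\in(0,1)$ and $2<p<\frac4{2-s}$ there are $\gamma<1$ and a solution in $B_1$ that is not $C^{1,\gamma}$ near any point of $\{x_1=0\}\cap B_1$.
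\item[(b)] For every $p>2$ and $\frac1{p-1}<\gamma<1$, such a solution exists for all $s$ close enough to $1$.
\end{itemize}
\end{thm}

The mechanism is nonlocal. A solution can have a local minimum, and the long jumps then act as a source for the short ones. The inequality $\gamma_*\ge1/(p-1)$, which is tied to the $C^{p'}$ conjecture, is trivial for $n=1$. It holds for $n=2$ \cite{IM,ATU}, and in each dimension when $p$ is close to $2$ \cite{LL} or large \cite{MWZ}. In all these cases the two theorems match.

\begin{cor}
If $\gamma_*(n,p)\ge\frac1{p-1}$, the optimal interior H\"older exponent of the gradient of solutions of \eqref{eq} converges to $\frac1{p-1}$ as $s\to1$.
\end{cor}

Long jumps also have the opposite effect: they rule out all weak singularities. For a solution in $\Omega$ define
\[
\Sigma=\Big\{x\in\Omega:\ \nabla u(x)=0\ \text{ and }\ \limsup_{y\to x}\frac{|\nabla u(y)|}{|y-x|^{\alpha/(p-2)}}>0\Big\}.
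\]

\begin{thm}\label{C}
Let $p>\max\{3,\frac4{2-s}\}$, which holds for instance when $p\ge4$, and let $u$ be a solution in $\Omega$.
\begin{itemize}
\item[(a)] $\Sigma$ is closed in $\Omega$, and it is exactly the set of points near which $u$ is not $C^2$.
\item[(b)] In $\Omega\setminus\Sigma$, $u$ is locally $C^\beta$ for every $\beta<p-\max\{1,\alpha\}$, and it is $C^\infty$ if $p$ is an even integer.
\item[(c)] The Hausdorff dimension of $\Sigma$ is at most $n-\eps_0$, where $\eps_0=\eps_0(n,s,p)>0$.
\end{itemize}
\end{thm}

Thus for even $p$ there is a gap: a solution that is $C^\beta$ for one $\beta>sp/(p-2)$ is smooth. There is no such gap for the $p$-Laplacian, whose planar solutions can be singular at critical points of arbitrarily high order \cite{IM}. Both sides of the gap occur in our range.

\begin{thm}\label{D}
For $p>3$ there is $\alpha_0(n,p)>0$ such that $\Sigma$ is empty for every solution whenever $0<\alpha<\alpha_0$.
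\end{thm}

For example, take $p=4$, so that $\frac12<s<1$. All solutions are $C^\infty$ when $s$ is near $\frac12$. When $s$ is near $1$ they are in general no better than $C^{4/3+o(1)}$. For every $s$ they are $C^\infty$ outside a closed null set.

The paper is arranged as follows. Section 2 collects known facts and computes the effect of the tails on a blow-up. The blow-up scheme follows Serra \cite{Ser}. In Section 3 we prove that flat solutions have nearly constant gradient, and deduce Theorem \ref{A}. This uses the method of Ishii and Lions \cite{IL}, which was applied to \eqref{eq} in \cite{BT} and to this same purpose in \cite{GJS}. We need it uniformly in $s$, in the size of the tails and, as in \cite{IS}, in the slope. Section 4 contains the singular solutions. In Section 5 we prove Theorems \ref{C} and \ref{D}. There the usual Schauder bootstrap is replaced by a paralinearization in the spirit of Bony \cite{Bo}, combined with a maximum principle at each frequency.

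Some questions are not settled here. We do not find the optimal exponent for intermediate $s$, and we do not know whether the passage from smooth to singular happens at a single value of $s$. Theorem \ref{B} shows that $\eps_0$ cannot exceed $1$ in general, and it is natural to ask whether $\eps_0=1$ is admissible. Finally, our proofs use the variational structure of \eqref{eq} and do not cover the second difference operators of \cite{Y}.

\section{Preliminaries}

We write
\[
q=p-2,\quad \sigma=sp=q+\alpha,\quad \kappa=\min\{q,1\},\quad D_zu(x)=u(x+z)-u(x),\quad k(z)=\frac{2-\alpha}{|z|^{n+\sigma}} .
\]
Note that $2-\alpha=p(1-s)$ and $\int_{B_\rho}|z|^{q+2}k=|\mathbb S^{n-1}|\rho^{2-\alpha}$. We will use the elementary inequalities
\begin{equation}\label{elem}
F(t)-F(t-h)\ge c|t|^qh\quad(h\ge0),\qquad |F'(t)-F'(t')|\le C(|t|+|t'|)^{q-\kappa}|t-t'|^\kappa .
\end{equation}
Fix a radially nonincreasing $\chi\in C_c^\infty(B_1)$ equal to $1$ in $B_{1/2}$. Put $\chi_\rho=\chi(\cdot/\rho)$, $k_\rho=\chi_\rho k$ and
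\[
Iu(x)=\PV\int F(D_zu(x))k(z)\,dz,\qquad I_\rho u(x)=\PV\int F(D_zu(x))k_\rho(z)\,dz .
\]

\begin{defi}
A solution in $\Omega$ is a function $u\in L^\infty(\R^n)\cap W^{s,p}_{loc}(\Omega)$ such that
\[
-\frac12\iint F(D_zu(x))D_z\phi(x)k(z)\,dx\,dz=0\qquad\text{for all }\phi\in C_c^\infty(\Omega).
\]
\end{defi}

The following facts are known.

\begin{prop}\label{known}
\begin{itemize}
\item[(i)] \cite{GJS} Solutions belong to $C^{1,\gamma_0}_{loc}(\Omega)$ for some $\gamma_0(n,s,p)>0$.
\item[(ii)] \cite{KKL} Solutions are viscosity solutions. That is, if a $C^2$ function $\phi$ touches $u$ from above at $x$ in $B_t(x)\subset\Omega$, and $\tilde\phi$ equals $\phi$ in $B_t(x)$ and $u$ elsewhere, then $I\tilde\phi(x)\ge0$. The opposite inequality holds for contact from below.
\item[(iii)] \cite{KKP} If $U\in L^\infty(\R)$ is Lipschitz near $[-L,L]$, the Dirichlet problem in $(-L,L)$ with exterior datum $U$ has a unique variational solution. It is continuous near $[-L,L]$ and lies between $\inf U$ and $\sup U$. By uniqueness it is even if $U$ is.
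\end{itemize}
\end{prop}

We use (i) only qualitatively. For continuous $f$, the equation $I_\rho u=f$ will mean that both the weak and the viscosity formulation hold, with kernel $k_\rho$ and right-hand side $f$. An even part of the kernel that vanishes near the origin can always be moved to the right-hand side.

\begin{defi}
Let $a\in\R^n$ and $N=(1+|a|)^q$. We write $u\in\cS_\rho(\Lambda,a)$ if $u\in C^1(B_{2\rho})$, $|\nabla u-a|\le\Lambda$ in $B_{2\rho}$, and
\[
I_\rho u=\mu u+\ell+h\quad\text{in }B_\rho,
\]
where $\mu\ge0$ is a constant, $\ell$ is affine, and $h\in C^1$ with $|\nabla h|\le\Lambda N$.
\end{defi}

No bound is imposed on $\mu$ or $\ell$. In the weak formulation we may subtract $F(a\cdot z)$ from $F(D_zu)$, and the difference is at most $CN|z|^{q+1}$. Hence, for $u\in\cS_\rho(\Lambda,a)$ and $\phi\in C_c^\infty(B_\rho)$,
\begin{equation}\label{weak}
\Big|\int\phi\, I_\rho u\Big|\le C(n,p,\rho,\Lambda,\phi)\,N .
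\end{equation}

We now set up the blow-up. A solution in $B_5$ is \emph{normalized} if
\[
|\nabla u|\le1\ \text{ in }B_4,\qquad (2-\alpha)|u|^{q+1}\le1\ \text{ in }\R^n .
\]
Let $\omega(R)=\sup_{B_R}|\nabla u-\nabla u(0)|$ and fix $\gamma\in(0,1)$. A pair $(r,\Theta)$ with $0<r\le1\le\Theta$ is \emph{admissible} if $\omega(R)\le\Theta R^\gamma$ for $r\le R\le4$. Its \emph{blow-up} is
\[
\tilde u(x)=\frac{u(rx)-u(0)}{\Theta r^{1+\gamma}}=a\cdot x+w(x),\qquad a=\nabla\tilde u(0).
\]
Thus
\begin{equation}\label{growth}
w(0)=0,\qquad\nabla w(0)=0,\qquad |\nabla w(x)|\le\max\{1,|x|\}^\gamma\ \text{ in }B_{4/r}.
\end{equation}
The pair \emph{improves} if $\sup_{B_1}|\nabla w|\le\frac12$. In that case $(r/2,\Theta)$ is admissible too. Since $(r_1,2r_1^{-\gamma})$ is always admissible, we see that
\begin{equation}\label{iter}
\text{if all admissible pairs with $r\le r_1$ improve, then $\omega(R)\le2(R/r_1)^\gamma$ for all $R\le4$.}
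\end{equation}
Finally let $\Theta(r)=\max_{r\le R\le4}R^{-\gamma}\omega(R)$. We call $r\le1$ a \emph{record} if $\Theta(r)=r^{-\gamma}\omega(r)\ge1$. Then $(r,\Theta(r))$ is admissible and its blow-up has $\sup_{B_1}|\nabla w|=1$.

\begin{lem}\label{tail}
Let $\tilde u$ be the blow-up of an admissible pair, $1\le\rho\le1/r$, and $\lambda=\alpha-\gamma(q+1)$.
\begin{itemize}
\item[(a)] If $\lambda>-\kappa$, then $I_\rho\tilde u=\mu_\rho w+\ell+h$ in $B_\rho$, where $\ell$ is affine, $h(0)=0$, $|\nabla h(x)|\le CN\rho^{-\lambda-\kappa}|x|^\kappa$, and
\[
\mu_\rho=\int F'(\tilde u(z))(k-k_\rho)\,dz=\frac{r^\alpha}{(\Theta r^\gamma)^q}\int F'(D_zu(0))(k-k_{\rho r})\,dz .
\]
In particular $\tilde u\in\cS_\rho(C\rho,a)$.
\item[(b)] If $\lambda>0$, then $|\nabla I_\rho\tilde u|\le CN(2-\alpha+r^\lambda)$ in $B_\rho$.
\item[(c)] If $\lambda>1$, then $|I_\rho\tilde u(0)|\le CN(2-\alpha+r^{\lambda-1})$.
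\end{itemize}
The constants depend only on $n$, $p$ and a positive lower bound for $\lambda+\kappa$, $\lambda$ and $\lambda-1$ respectively.
\end{lem}

\begin{proof}
Let $R$ run over $2\rho,4\rho,\dots,R_*$, where $R_*=2^J\rho\in(\frac1{2r},\frac1r]$. Then $-I_\rho\tilde u=\sum_RT_R+T_\infty$, where $T_R$ and $T_\infty$ are the integrals of $F(D_z\tilde u)$ against $k_R-k_{R/2}$ and $k-k_{R_*}$. For $x\in B_\rho$,
\[
\nabla T_R(x)=\int H(x,y)(\nabla w(y)-\nabla w(x))\,dy,\qquad H(x,y)=F'(\tilde u(y)-\tilde u(x))(k_R-k_{R/2})(y-x).
\]
Only $y\in B_{2R}$ contribute, and $|\nabla\tilde u|\le2(1+|a|)R^\gamma$ there. So $H\le C(2-\alpha)NR^{\gamma q-n-\alpha}$, and by \eqref{elem} $|H(x,y)-H(0,y)|$ obeys the same bound times $(|x|/R)^\kappa$. With $m_R=\int H(0,y)\,dy$ we get
\begin{equation}\label{TR}
\frac{|T_R(0)|}R+|\nabla T_R(x)|+\frac{|\nabla T_R(x)-\nabla T_R(0)+m_R\nabla w(x)|}{(|x|/R)^\kappa}\le C(2-\alpha)NR^{-\lambda}.
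\end{equation}
For the first term we subtracted the odd function $F(a\cdot z)$ from the integrand.

Next, $T_\infty(x)=\Theta^{-q-1}r^{\lambda-1}T(rx)$, where $T(x)=\int F(u(y)-u(x))(k-k_{rR_*})(y-x)\,dy$. Differentiating in $x$ gives $\nabla T=b-m\nabla u$ with $m(x)=\int F'(D_zu(x))(k-k_{rR_*})$. Because $u$ is normalized, $T$, $b$ and $m$ are bounded in $C^{0,\kappa}(B_1)$ by $C(n,p)$. Hence $T_\infty$ satisfies \eqref{TR} with $R=1/r$, with $\int F'(\tilde u)(k-k_{R_*})$ in place of $m_R$, and with right-hand side $Cr^\lambda$. Summing geometric series gives all three statements.
\end{proof}

\section{Compactness and H\"older regularity of the gradient}

The blow-ups are equi-Lipschitz modulo linear functions, so they converge uniformly along subsequences. The next lemma upgrades this to convergence of gradients.

\begin{lem}\label{flat}
Given $\Lambda\ge1$ and $\theta,\alpha_1\in(0,1)$ there is $\delta=\delta(n,p,\Lambda,\theta,\alpha_1)>0$ with the following property. If $\alpha\ge\alpha_1$, $u\in\cS_1(\Lambda,a)$ and $w=u-a\cdot x$ has $\osc_{B_2}w\le\delta$, then $|\nabla w(0)|\le\theta$.
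\end{lem}

\begin{proof}
Write the right-hand side as $f=\mu w+b\cdot x+h$, absorbing a constant into $h$. Apply \eqref{weak} to $\nabla\phi$, where $\int\phi=1$. This gives
\begin{equation}\label{b}
|b|\le CN+C\mu\delta .
\end{equation}
Replacing $\theta$ by $\theta/4$ if necessary, we may assume $|a|\notin[\theta/2,5\theta/4]$. Fix $\tau>0$ with $\tau(n+q)<\min\{\kappa/2,\alpha_1/4\}$, and let $g(d)=\theta(d-d^{1+\tau})$. It suffices to show that
\[
w(x)-w(y)-g(|x-y|)-|x|^2\le0\qquad\text{for }x,y\in\overline B_{1/4}.
\]
Suppose that this function has a positive maximum at $(x,y)$, and write $x-y=de$ with $d\ge0$, $|e|=1$. Then $0<d\le C\delta$ and $|x|^2\le\Lambda d$, so both points are close to $0$. Put $\xi=a+g'(d)e$. For small $\delta$ we have $g'(d)\in[3\theta/4,\theta]$, hence $|\xi|\ge c(1+|a|)$.

Smooth functions touch $u$ from above at $x$ and from below at $y$. Using them in balls of radius $t\to0$, and then \eqref{b} and $w(x)-w(y)\ge cd$, we obtain for small $\delta$
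\begin{equation}\label{lower}
\liminf_{t\to0}\int_{|z|>t}\big[F(D_zu(x))-F(D_zu(y))\big]k_1\,dz\ge f(x)-f(y)\ge-CNd .
\end{equation}

We estimate this integral from above. For $|z|\le\sqrt d$, maximality gives
\begin{equation}\label{par}
D_zu(x)\le D_zu(y)+2x\cdot z+|z|^2 ,
\end{equation}
and for $|z|\le1$ we have $D_zu(x)\le D_zu(y)+\Lambda d$. Thus
\[
D_zu(x)-D_zu(y)\le C\min\{d,\sqrt d\,|z|\}\le Cd^{1-\alpha/4}|z|^{\alpha/2},
\]
and the region $|z|>d/2$ contributes at most $CNd^{1-\alpha+\alpha/4}$.

For $|z|\le d/2$ let $Q(z)=g(|de+z|)-g(d)-g'(d)e\cdot z$, so that $|Q(z)|\le C|z|^2/d$. Moving one point at a time gives
\[
D_zu(x)\le\xi\cdot z+Q(z)+2x\cdot z+|z|^2,\qquad D_zu(y)\ge\xi\cdot z-Q(-z).
\]
Set $m(z)=\min\{D_zu(y)-\xi\cdot z,\ Q(z)\}$. Then $|m|\le C|z|^2/d$, and with \eqref{par},
\[
D_zu(x)\le\xi\cdot z+m+2x\cdot z+|z|^2,\qquad D_zu(y)\ge\xi\cdot z+m .
\]
By \eqref{elem},
\[
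F(D_zu(x))-F(\xi\cdot z+m)\le\big[F((\xi+2x)\cdot z)-F(\xi\cdot z)\big]+CNd^{\kappa/2-1}|z|^{q+2}.
\]
The bracket is odd, so this contributes at most $CNd^{1-\alpha+\kappa/2}$.

The remaining term $F(\xi\cdot z+m)-F(D_zu(y))$ is nonpositive. Consider the double cone
\[
\mathcal C=\{z:\ |z|\le d/2,\ |z-(z\cdot e)e|\le d^\tau|z|\}.
\]
For $z\in\mathcal C$ and $0\le t\le1$, the component of $z$ orthogonal to $de+tz$ has length at most $2d^\tau|z|$. Taylor's formula therefore gives $Q(z)\le(-cd^{\tau-1}+Cd^{2\tau-1})|z|^2\le-c'd^{\tau-1}|z|^2$. So in $\mathcal C$ we have $D_zu(y)\ge\xi\cdot z$ and $m=Q$, and by \eqref{elem} the remaining term contributes at most
\[
-cd^{\tau-1}\int_{\mathcal C}|\xi\cdot z|^q|z|^2k\,dz\le-cNd^{1-\alpha+\tau(n+q)} .
\]
Here we used that $|\xi\cdot z|\ge cd^\tau|\xi||z|$ for a fixed proportion of the directions in $\mathcal C$. Comparing with \eqref{lower},
\[
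cd^{\tau(n+q)}\le C\big(d^{\kappa/2}+d^{\alpha/4}+d^\alpha\big),
\]
which is false for small $\delta$.
\end{proof}

\begin{cor}\label{C1}
Let $u_j=a_j\cdot x+w_j\in\cS_\rho(\Lambda,a_j)$, with orders $\alpha_j\ge\alpha_1>0$, and let $w_j\to w$ uniformly in $B_\rho$. If $w$ is differentiable at $\bar x\in B_\rho$ and $x_j\to\bar x$, then $\nabla w_j(x_j)\to\nabla w(\bar x)$. In particular, if $w\in C^1$ the gradients converge locally uniformly.
\end{cor}

\begin{proof}
The gradient of $I_\rho u_j-I_tu_j$ is at most $CN_jt^{-\alpha_j}$. Hence, for small $t$ and large $j$, the function $t^{-1}u_j(x_j+t\,\cdot)$ belongs to $\cS_1(\Lambda',a_j+\nabla w(\bar x))$ with $\Lambda'$ independent of $t$ and $j$. Given $\theta$, Lemma \ref{flat} applies to it if we first take $t$ small and then $j$ large.
\end{proof}

Together with \eqref{growth}, this shows the following. If a sequence of blow-ups as in Lemma \ref{tail}(a), with orders bounded below and $r_j\to0$, has $w_j$ converging to an affine function, then the corresponding pairs improve for large $j$.

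\begin{lem}\label{limit}
In the setting of Corollary \ref{C1}, let $\alpha_j\to2$, and let $N_j^{-1}I_\rho u_j$ converge uniformly in $B_\rho$ to a constant $f$. There is $c_0=c_0(n,p)>0$ such that in $B_\rho$:
\begin{itemize}
\item[(i)] if $a_j\to a$, then $c_0\Delta_p(a\cdot x+w)=(1+|a|)^qf$ in the weak sense;
\item[(ii)] if $|a_j|\to\infty$ and $a_j/|a_j|\to e$, then $c_0(\Delta w+q\,\partial_{ee}w)=f$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\phi$ be smooth, and let $w-\phi$ have a strict maximum over $\overline B_{2t}(\bar x)\subset B_\rho$ at $\bar x$. Then $w_j-\phi$ has a maximum at points $x_j\to\bar x$. Use $a_j\cdot x+\phi$ as a test function in $B_t(x_j)$. After subtracting $F(a_j\cdot z)$, the region $|z|>t$ contributes $O((2-\alpha_j)N_j)$. For $|z|<t$, with $\xi_j=a_j+\nabla\phi(x_j)$,
\[
F(a_j\cdot z+D_z\phi(x_j))=F(\xi_j\cdot z)+\tfrac{q+1}2|\xi_j\cdot z|^qD^2\phi(x_j)z\cdot z+O(N_j|z|^{q+2+\kappa}).
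\]
Let $\xi=\lim\xi_j/(1+|a_j|)$. Integrating and dividing by $N_j$, we find
\[
f\le\tfrac{q+1}2\int_{\mathbb S^{n-1}}|\xi\cdot z|^qD^2\phi(\bar x)z\cdot z\,dz=c_0\big(|\xi|^q\Delta\phi+q|\xi|^{q-2}D^2\phi\,\xi\cdot\xi\big)(\bar x).
\]
Contact from below is symmetric. So both equations hold in the viscosity sense, and viscosity solutions of (i) are weak solutions by \cite{JJ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We claim that all admissible pairs of all normalized solutions improve if $2-\alpha$ and $r$ are small. Otherwise there are blow-ups $a_j\cdot x+w_j$ of pairs that do not improve, with $\alpha_j\to2$ and $r_j\to0$. Along a subsequence $w_j\to w$ locally uniformly, $|w|\le(1+|x|)^{1+\gamma}$, and one of the cases of Lemma \ref{limit} occurs. Since $\lambda_j\to2-\gamma(q+1)>1$, Lemma \ref{tail} shows that Lemma \ref{limit} applies for each $\rho$, with $f=0$. In case (i), $w$ is affine because $\gamma<\gamma_*$. In case (ii) it is affine because $\gamma<1$. This contradicts Corollary \ref{C1}.

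By \eqref{iter}, normalized solutions satisfy $\omega(R)\le CR^\gamma$. Now let $u$ be as in the theorem, and let $K$ be the sum in parentheses. Put $d=d(x)=\frac32-|x|$ and $M=\sup_{B_{3/2}}d|\nabla u|$, which is finite. The function $u(x+\frac d{10}\,\cdot)$ divided by $C(M+K)$ is normalized, so
\[
d\,|\nabla u(y)-\nabla u(x)|\le C(M+K)(|y-x|/d)^\gamma\qquad\text{for }|y-x|\le d/10 .
\]
Integrating along a segment of length $td$ in the direction of $\nabla u(x)$ gives $M\le2K/t+C(M+K)t^\gamma$. For small $t$ we get $M\le CK$, and the theorem follows.
\end{proof}

\section{Existence of singular solutions}

It is enough to prove Theorem \ref{B} for $n=1$. Indeed, if $u$ is a solution in $(-1,1)$, then $u(x_1)$ is a solution in $\{|x_1|<1\}$, as one sees by integrating the weak formulation in the other variables. Our solutions will be even.

We start with part (a). Its hypothesis reads $\sigma>2q$. For $\beta\le2$ close to $2$ we then have
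\[
0<\nu:=\beta(q+1)-\sigma<\beta .
\]
For large $R$ let
\[
U(y)=\begin{cases}|y|^\beta&|y|\le R,\\ -A&|y|>R,\end{cases}\qquad A=(2\sigma/\nu)^{\frac1{q+1}}R^\beta .
\]
For $\xi,y>0$ put
\[
\bar k(\xi,y)=k(y-\xi)+k(y+\xi),\qquad \Psi(\xi,y,\tau)=\partial_\xi\big[F(U(y)-U(\xi)+\tau)\,\bar k(\xi,y)\big].
\]
If $y\ge2\xi$, then $\bar k$ is comparable to $y^{-1-\sigma}$ and $\partial_\xi\bar k$ is comparable to $\xi y^{-3-\sigma}$.

\begin{lem}\label{power}
\begin{itemize}
\item[(i)] $IU$ is continuous on $[0,1]$, and $IU(0)=-2(2-\alpha)R^\nu/\nu$.
\item[(ii)] Let $W$ be bounded and equal to $|y|^\beta$ near $0$. If $u$ is a solution near $0$ and $u\le u(0)+W$ in $\R$, then $IW(0)\ge0$.
\item[(iii)] As $R\to\infty$, $(IU)'(\xi)=(G_\beta+o(1))\xi^{\nu-1}$ uniformly for $0<\xi\le1$. The constant $G_\beta$ is continuous in $\beta$, and $G_2>0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\phi_\eps(y)=(y^2+\eps^2)^{\beta/2}$ with $\eps\ge0$, and let $b=|y|+\eps\le t$. For $|z|<b/2$ we have $|F(D_z\phi_\eps)+F(D_{-z}\phi_\eps)|\le Cb^{(\beta-1)q+\beta-2}|z|^{q+2}$, and for $|z|\ge b/2$ we have $|D_z\phi_\eps|\le C|z|^\beta$. Hence
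\[
\Big|\PV\int_{|z|<t}F(D_z\phi_\eps(y))k\,dz\Big|\le Ct^\nu .
\]
With $\eps=0$ this gives the continuity of $IU$ at $0$, and the value $IU(0)$ is a direct computation. In (ii), the maximum of $u-2\phi_\eps$ on a small interval $[-2t,2t]$ is attained at points that tend to $0$ with $\eps$. The viscosity inequality there gives, as $\eps\to0$,
\[
\int_{|z|>t}F(W(z))k\,dz\ge\int_{|z|>t}F(D_zu(0))k\,dz\ge-Ct^\nu ,
\]
and we let $t\to0$.

For (iii), let $J_R(\xi)=\PV\int_{-R}^RF(|y|^\beta-\xi^\beta)k(y-\xi)\,dy$. This is $C^1$ for $0<\xi<R$, since near the diagonal $F(y^\beta-\xi^\beta)$ is $F(y-\xi)$ times a smooth function. For $y\ge2\xi$,
\[
\big|\partial_\xi[F(y^\beta-\xi^\beta)\bar k(\xi,y)]\big|\le C\big(\xi y^{\nu-3}+\xi^{\beta-1}y^{\nu-\beta-1}\big).
\]
So $J_R'(\xi)$ converges as $R\to\infty$, with error $O(\xi R^{\nu-2}+\xi^{\beta-1}R^{\nu-\beta})=o(1)\xi^{\nu-1}$. By scaling the limit is $G_\beta\xi^{\nu-1}$, and $G_\beta$ is continuous by dominated convergence. The derivative of $IU-J_R=-F(A+\xi^\beta)\int_R^\infty\bar k\,dy$ obeys the same bound as the error.

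For $\beta=2$, substitute $y=\xi+z$ before differentiating. The terms coming from the endpoints are $O(R^{2q-\sigma})$, so
\[
G_2=2\int_0^\infty\big[F'(2z+z^2)-F'(2z-z^2)\big]z\,k(z)\,dz>0 .\qedhere
\]
\end{proof}

The usual comparison principle cannot give a lower bound for $u(x)-u(0)$, since $u(0)$ is unknown. We prove instead that the monotonicity of $IU$ forces the monotonicity of $u-U$.

\begin{proof}[Proof of Theorem \ref{B}(a)]
We will choose first a large $Y\ge2$, then $\beta<2$ close to $2$, and then a large $R\ge Y$. Let $u$ be the even solution in $(-1,1)$ with exterior datum $U$, and $v=u-U$. For large $R$, Lemma \ref{power} gives $IU<0$ in $[-1,1]$. So $v$ has no positive maximum, that is, $v\le0$. Moreover $u\ge1-A$ in $[-1,1]$. Otherwise, at a point $x$ where $u$ attains its minimum over $[-1,1]$, we would have
\[
0\ge F(A)\int_{1<|y|<2}k(y-x)\,dy-\int_{|y|>R}k(y-x)\,dy>0 .
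\]
Thus $-A\le v\le0$.

We claim that $v$ is nondecreasing on $[0,1]$. This gives $u(y)-u(0)\ge|y|^\beta$. As $u'(0)=0$, it follows that $u$ is not $C^{1,\gamma}$ near $0$ for any $\gamma>\beta-1$.

Suppose that $v(x)-v(x')$ has a positive maximum over $0\le x\le x'\le1$. At the maximum $x<x'<1$. Also $v(y)\le v(x)$ for $|y|\le x'$, and $v(y)\ge v(x')$ for $|y|\ge x$. Let $t(y)$ be the point of the interval $[v(y)-v(x),\,v(y)-v(x')]$ closest to $0$. Then $t$ is even, $t\le0$ on $[0,x']$, $0\le t\le A$ on $[x,\infty)$, and $t=0$ in a neighborhood of $[x,x']$. With $W=U+t$ we have
\[
W+v(x')\le u\le W+v(x)\quad\text{in }\R,
\]
with equality on the left at $x'$ and on the right at $x$. Therefore $IW(x')\le0\le IW(x)$, where we use Lemma \ref{power}(ii) if $x=0$. The function $IW$ is continuous on $[x,x']$, so we reach a contradiction once we show that
\[
(IW)'(\xi)=(IU)'(\xi)+\int_0^\infty\big[\Psi(\xi,y,t(y))-\Psi(\xi,y,0)\big]dy>0\qquad\text{for }x<\xi<x' .
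\]

Let first $0<y\le Y\xi$. Since $k(y-\xi)\ge k(y+\xi)$,
\[
\operatorname{sgn}(y-\xi)\,\partial_\xi\log\bar k\ge\frac{1+\sigma}2\Big|\frac1{y-\xi}-\frac1{y+\xi}\Big|=\frac{(1+\sigma)\xi}{|y^2-\xi^2|} .
\]
On the other hand, integrating $\eta^{\beta-1}\ge(Y\xi)^{\beta-2}\eta$ between $\xi$ and $y$ gives
\[
\frac{q\,U'(\xi)}{|U(y)-U(\xi)|}\le\frac{2qY^{2-\beta}\xi}{|y^2-\xi^2|} .
\]
We take $\beta$ so close to $2$ that $2qY^{2-\beta}\le1+\sigma$. Then $\partial_\tau\Psi=\partial_\xi[F'(U(y)-U(\xi)+\tau)\bar k]$ has the sign of $y-\xi$ whenever $\tau$ does. As $t(y)$ has this sign, the integrand is nonnegative.

For $y>R$ and $0\le\tau\le A$, both $F'(A+\xi^\beta-\tau)$ and $\bar k$ increase with $\xi$. So the integrand is again nonnegative.

For $Y\xi<y\le R$ and $\tau\ge0$ we have $\Psi=B^{q+1}\partial_\xi\bar k-(q+1)B^qU'(\xi)\bar k$, where $B=U(y)-U(\xi)+\tau>0$. Minimizing in $B$,
\[
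\Psi(\xi,y,t(y))\ge-C\frac{(U'(\xi)\bar k)^{q+1}}{(\partial_\xi\bar k)^q}\ge-C\xi^{\nu-2}(y/\xi)^{2q-1-\sigma}.
\]
Also $\Psi(\xi,y,0)\le C\xi^{\nu-2}(y/\xi)^{\nu-3}$, and $\nu-3\le2q-1-\sigma$. Altogether
\[
(IW)'(\xi)\ge\big(G_\beta-o(1)-CY^{2q-\sigma}\big)\xi^{\nu-1},
\]
with $C=C(s,p)$. Since $G_2>0$ and $\sigma>2q$, this is positive for suitable $Y$, $\beta$ and $R$.
\end{proof}

For part (b) we show that a singular profile, once it appears at a small scale, reproduces itself at all smaller scales.

\begin{proof}[Proof of Theorem \ref{B}(b)]
We may assume $1<\gamma(q+1)<2$. Fix $\gamma'$ with $\frac1{q+1}<\gamma'<\gamma$. We claim that there is $r_1>0$ such that, for $s$ close to $1$, every record $r\le r_1$ of an even normalized solution satisfies
\begin{equation}\label{rec}
\omega(r/2)\ge2^{-\gamma'}\omega(r).
\end{equation}
Otherwise take records $r_j\to0$ violating \eqref{rec}, with $\alpha_j\to2$. Their blow-ups $w_j$ are even, and $a_j=0$. By Lemma \ref{tail}(b) and \eqref{weak}, along a subsequence $I_2w_j$ converges uniformly to a constant, and $w_j\to w$. By Lemma \ref{limit}, $F(w')$ is affine in $(-2,2)$. It is odd, so $|w'|=b|x|^{1/(q+1)}$. By Corollary \ref{C1} the derivatives converge uniformly on $[-1,1]$. Hence $b=1$ and $\omega(r_j/2)/\omega(r_j)\to2^{-1/(q+1)}>2^{-\gamma'}$, a contradiction.

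By \eqref{rec}, a record $r\le r_1$ is followed by a record $r'\in[r/2,r)$ with $\Theta(r')\ge2^{\gamma-\gamma'}\Theta(r)$. So a single such record makes $r^{-\gamma}\omega(r)$ unbounded, and it remains to produce one.

Let $u_s$ be the even solution in $(-5,5)$ that equals $0$ for $5\le|y|\le6$ and $-(2-\alpha)^{-1/(q+1)}$ for $|y|>6$. Then $u_s\le0$. Let $\phi(y)=K(e^y-e^6)$. If $u_s-\phi$ has a negative minimum over $[-6,6]$, it is attained at some $x\in(-5,5)$, and
\[
0\ge\PV\int_{|x+z|<6}F(D_z\phi(x))k\,dz-\int_{|z|>1}|z|^{-1-\sigma}dz .
\]
As $s\to1$ the first integral tends to $(q+1)(Ke^x)^{q+1}$, uniformly in $x$. For a large fixed $K$ this is impossible. Thus $u_s$ is bounded in $[-6,6]$ uniformly as $s\to1$. By Theorem \ref{A} the family is precompact in $C^1([-4,4])$, and a fixed small multiple of $u_s$ is normalized.

In $(-1,1)$ we have $I_1u_s=-\int F(D_zu_s)(k-k_1)\ge c>0$ for $s$ near $1$, because the points $|y|\le6$ contribute $O(2-\alpha)$. Passing to the limit in the weak formulation, any limit $u$ satisfies $(F(u'))'\ge c$ and $u'(0)=0$. Hence $\liminf_{s\to1}\omega(r)\ge c'r^{1/(q+1)}$ for every $r<1$. Since $\gamma>\frac1{q+1}$, there is $r_2<r_1$ such that $\Theta(r_2)>2r_1^{-\gamma}\ge\Theta(r_1)$ for $s$ close to $1$. So $[r_2,r_1)$ contains a record.
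\end{proof}

\section{Regularity away from the singular set}

In this section $q>\max\{1,\alpha\}$, which is the hypothesis of Theorem \ref{C}. In particular $\kappa=1$. We may assume that $u$ is not almost everywhere constant in $\R^n$. Then, by monotone convergence and compactness, for $x$ in a compact subset of $\Omega$ and all small $\rho$,
\begin{equation}\label{mu0}
\int F'(D_zu(x))(k-k_\rho)\,dz\ge\mu_0>0 .
\end{equation}
This is the ellipticity that remains at a critical point. Let $\bar\beta=\infty$ if $p$ is an even integer, with the convention $r^{\infty}=0$ for $r<1$, and let $\bar\beta=p-\max\{1,\alpha\}$ otherwise. Note that $\bar\beta>2$.

\begin{prop}\label{boot}
Let $u\in C^{1,\gamma}_{loc}(\Omega)$ be a solution, $0<\gamma<1$. Assume that $\gamma>\alpha/q$, or that $\nabla u\neq0$ in $\Omega$. Then $u\in C^\beta_{loc}(\Omega)$ for every $\beta<\bar\beta$.
\end{prop}

\begin{proof}
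Let $\eps=\gamma-\alpha/q$ in the first case and $\eps=\gamma$ in the second. Assume that $u\in C^\beta_{loc}(\Omega)$ for a noninteger $\beta\in[1+\gamma,\bar\beta)$, and put $\tau=\frac14\min\{\eps,\bar\beta-\beta\}$.

Let $\psi=\Delta^J\varphi$, where $\varphi\in C_c^\infty(B_1)$ is a standard mollifier and $J$ is so large that $\psi$ annihilates all the polynomials occurring below. Let $\psi_r=r^{-n}\psi(\cdot/r)$ and $u_r=\psi_r*u$. We use the characterization of H\"older spaces by local means \cite{Tr}: for noninteger $b\in(0,2J)$, a bounded function belongs to $C^b_{loc}$ if and only if $u_r=O(r^b)$ locally uniformly. We will prove that
\begin{equation}\label{goal}
|\eta u_r|\le Cr^{\beta+\tau}\qquad\text{for }0\le\eta\in C_c^\infty(\Omega)\text{ and small }r .
\end{equation}
Iterating this proves the proposition. Constants may depend on $u$ and $\eta$.

Fix $R_0<1$ small compared with the distance from $\operatorname{supp}\eta$ to $\partial\Omega$. For $x_0\in\operatorname{supp}\eta$ set
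\[
S(t)=|\nabla u(x_0)|+t^{\alpha/q},\qquad E(t)=S(t)^qt^{-\alpha},\qquad K(z)=F'(D_zu(x_0))k(z).
\]
The function $E$ is nonincreasing, and $E\ge1$. In both cases of the hypothesis,
\begin{equation}\label{S}
t^\gamma\le Ct^\eps S(t)\qquad\text{for }t\le R_0 .
\end{equation}
Hence $|\nabla u|\le CS(t)$ in $B_t(x_0)$, and
\begin{equation}\label{K}
K(z)+|z||\nabla K(z)|\le CE(|z|)|z|^{-n}\qquad\text{for }|z|\le R_0 .
\end{equation}

\emph{Step 1: linearization.} Test the equation with $\phi=\psi_r(x_0-\cdot)$. By antisymmetry,
\begin{equation}\label{three}
-\frac12\int_{|z|\le r}k\int D_z\phi\,F(D_zu)\,dx\,dz+\int_{|z|>r}k_{R_0}\int\phi\,F(D_zu)\,dx\,dz+\int\phi\,\Phi(x,u(x))\,dx=0,
\end{equation}
where $\Phi(x,t)=\int F(u(y)-t)(k-k_{R_0})(y-x)\,dy$. In the first two terms, $F(D_zu)$ is integrated against a function that is supported in $B_{2r}(x_0)$, annihilates polynomials, and has $L^1$ norm at most $C\min\{1,|z|/r\}$.

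Fix $|z|\le R_0$, and let $Z=\max\{r,|z|\}$, $V=D_zu$ and $V_0=V(x_0)$. Write $V=P+Q$, where $P$ is the Taylor polynomial of $V$ at $x_0$, of degree $\lfloor\beta\rfloor$ if $|z|>r$ and of degree $\lfloor\beta\rfloor-1$ otherwise. With $b=\min\{\beta-1,1\}$ we have in $B_{2r}(x_0)$
\[
|Q|\le Cr^{\beta-1}\min\{r,|z|\},\qquad |P-V_0|\le Cr|z|Z^{b-1}.
\]
Both quantities are at most $Cr^\gamma|z|\le Cr^\eps S(Z)|z|$, while $|V_0|\le CS(Z)|z|$. By \eqref{elem},
\[
F(V)-F'(V_0)V=F(P)-F'(V_0)P+O\big(r^\eps S(Z)^q|z|^q|Q|\big).
\]
The last term contributes at most $CE(r)r^{\beta+\eps}|\log r|$ to \eqref{three}. If $p$ is even, $F(P)$ is a polynomial and contributes nothing. Otherwise, expanding $F$ at $V_0$, it is a polynomial up to an error $O(|P-V_0|^{q+1})$, which contributes at most
\[
C|\log r|\big(r^{q+1}+r^{b(q+1)+1-\alpha}\big).
\]
The first power is at most $r^{\bar\beta}$, and so is the second if $b=1$. If $b=\beta-1$, the second is $r^{\beta}r^{bq-\alpha}\le CE(r)r^{\beta+\eps}$ by \eqref{S}.

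For the third term of \eqref{three}, let $P_0$ be the Taylor polynomial of $u$ at $x_0$ of degree $\lfloor\beta\rfloor$. In $B_r(x_0)$,
\[
\Phi(x,u)=\Phi(x,P_0)+\partial_t\Phi(x_0,u(x_0))(u-P_0)+O(r^{\beta+1}).
\]
The function $\Phi$ is as regular as $F$, so $\Phi(x,P_0)$ contributes $O(r^{\bar\beta}+r^{\beta+1})$. Writing $\delta g(x,z)=g(x+z)+g(x-z)-2g(x)$, we have shown that
\begin{equation}\label{lin}
\frac12\int_{|z|\le r}K\,\delta u_r(x_0,z)\,dz+\int_{|z|>r}K\chi_{R_0}D_zu_r(x_0)\,dz-u_r(x_0)\int K(1-\chi_{R_0})\,dz=O(\mathcal R),
\end{equation}
where $\mathcal R=E(r)r^{\beta+4\tau}|\log r|$.

\emph{Step 2: long jumps act by damping.} Let $\rho=r^{1-\tau}$, so that $E(r)\le r^{-2\tau}E(\rho)$. We have $u_r=r\operatorname{div}\big((\nabla\Delta^{J-1}\varphi)_r*u\big)$, and the convolution is $O(r^\beta)$. Integrating by parts and using \eqref{K},
\[
\Big|\int K(\chi_{R_0}-\chi_\rho)\,u_r(x_0+z)\,dz\Big|\le CE(\rho)\frac{r^{\beta+1}}\rho=CE(\rho)r^{\beta+\tau}.
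\]
So \eqref{lin} becomes
\begin{equation}\label{damp}
|\cL u_r-m\,u_r(x_0)|\le CE(\rho)r^{\beta+\tau},
\end{equation}
where
\[
\cL g=\frac12\int_{|z|\le r}K\,\delta g(x_0,z)\,dz+\int_{|z|>r}K\chi_\rho D_zg(x_0)\,dz,\qquad m=\int K(1-\chi_\rho)\,dz .
\]
We claim that $m\ge cE(\rho)$. If $|\nabla u(x_0)|\le\rho^{\alpha/q}$, this is \eqref{mu0}. If not, \eqref{S} gives $|\nabla u-\nabla u(x_0)|\le C\rho^\eps|\nabla u(x_0)|$ in $B_{2\rho}(x_0)$, and it suffices to integrate $K$ over $\rho<|z|<2\rho$.

\emph{Step 3: maximum principle.} Choose $x_0$ where $|\eta u_r|$ is largest. Replacing $u$ by $-u$ if necessary, $u_r(x_0)\ge0$ and $\cL(\eta u_r)\le0$. Since $|\nabla^ju_r|\le Cr^{\beta-j}$, \eqref{K} gives
\[
\big|\cL\big((\eta-\eta(x_0))u_r\big)\big|\le CE(r)\rho\,r^\beta\le CE(\rho)r^{\beta+\tau}.
\]
Multiplying \eqref{damp} by $\eta(x_0)$, we find $m\,\eta(x_0)u_r(x_0)\le CE(\rho)r^{\beta+\tau}$. This is \eqref{goal}.
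\end{proof}

To apply Proposition \ref{boot} at critical points we have to cross the exponent $\alpha/q$. Until the end of the proof of Theorem \ref{C} we fix
\[
\frac\alpha q<\gamma<\min\Big\{\alpha,\frac{\alpha+1}{q+1}\Big\}.
\]
Then $\gamma<1$ and $\lambda>-1$, so Lemma \ref{tail}(a) applies.

\begin{lem}\label{epsreg}
There are $M$ and $r_1>0$, depending on $n,s,p$, such that every admissible pair with $r\le r_1$ and $\mu_1\ge M$ improves.
\end{lem}

\begin{proof}
Otherwise take pairs that do not improve, with $r_j\to0$, $\mu_{1,j}\to\infty$ and $w_j\to w$ locally uniformly. By Corollary \ref{C1} it suffices to show that $w$ is affine. Let $\phi\in C_c^\infty(\R^n)$ be orthogonal to affine functions. For large $\rho$, Lemma \ref{tail}(a) gives
\begin{equation}\label{test}
\frac1{N_j}\int\phi\,I_\rho\tilde u_j=\frac{\mu_{\rho,j}}{N_j}\int w_j\phi+O(\rho^{-\lambda-1}).
\end{equation}
Also $0\le\mu_{1,j}-\mu_{\rho,j}\le C_\rho N_j$. If $\mu_{1,j}/N_j$ is unbounded, \eqref{weak} shows that $\int w\phi=0$ for all such $\phi$, so $w$ is affine.

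If it is bounded, then $|a_j|\to\infty$. We may assume that $a_j/|a_j|\to e$, and that $\mu_{\rho,j}/N_j$ converges for every integer $\rho$. These limits decrease to some $\mu\ge0$. Let $L_\rho$ and $L$ be the linear operators with kernels $F'(e\cdot z)k_\rho$ and $F'(e\cdot z)k$. By dominated convergence the left side of \eqref{test} tends to $\int wL_\rho\phi$. The gradients of the kernels are $O(|z|^{-n-\alpha-1})$ and $\int\phi=0$, so $|L_\rho\phi|\le C(1+|x|)^{-n-\alpha-1}$ uniformly in $\rho$. Since $\gamma<\alpha$, we can let $\rho\to\infty$. Applying the result to translates of $\phi(-\,\cdot)$ gives
\[
w*(L\phi-\mu\phi)=0 .
\]
We recall Wiener's theorem with a polynomial weight \cite{RS}: if $(1+|x|)^bg\in L^1$, $|w|\le C(1+|x|)^b$ and $w*g=0$, then $\hat g=0$ on the support of $\hat w$. Here $b=1+\gamma$. The symbol of $L-\mu$ is negative away from $0$, and for each $\xi\ne0$ we can choose $\phi$ with $\hat\phi(\xi)\ne0$. Hence $w$ is a polynomial, and it is affine because $\gamma<1$.
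\end{proof}

\begin{lem}\label{hole}
There is $c_1=c_1(n,s,p)>0$ such that, if $r\le\frac12$ is a record of a normalized solution, then $B_{2r}$ contains a ball of radius $c_1r$ without critical points.
\end{lem}

\begin{proof}
Otherwise there are blow-ups at records such that every ball of radius $1/j$ in $B_2$ contains a critical point of the $j$-th one. Then $|a_j|\le2$, and we may assume $a_j\to a$ and $w_j\to w$. By Corollary \ref{C1}, $\nabla w=-a$ at every point of $B_2$ where $w$ is differentiable. So the Lipschitz function $w$ is affine. By the same corollary and \eqref{growth}, $\nabla w_j\to0$ uniformly in $B_1$. But $\sup_{B_1}|\nabla w_j|=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The statements are local. After scaling we may assume that $u(x+\cdot)$ is normalized for every $x\in\overline B_1$. We write $\omega_x$ and $\Theta_x$ for the corresponding quantities.

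Suppose that $0\notin\Sigma$. If $\nabla u(0)\ne0$, Propositions \ref{known}(i) and \ref{boot} apply near $0$. Otherwise $|\nabla u(y)|=o(|y|^{\alpha/q})$. Choose $\eps$ with $\mu_0\eps^{-q}\ge M$, and then $R_1\le1$ such that $2\sup_{B_{2R}}|\nabla u|\le\eps R^{\alpha/q}$ for $R\le R_1$. Let $r_0$ be small and $\Theta=\eps r_0^{\alpha/q-\gamma}$, so that $\Theta\ge2R_1^{-\gamma}$. Then $(r_0,\Theta)$ is admissible at every center $x\in B_{r_0}$. By \eqref{mu0}, any admissible pair $(r,\Theta)$ with $r\le r_0$ has
\[
\mu_1\ge\frac{\mu_0r^\alpha}{(\Theta r^\gamma)^q}\ge\mu_0\eps^{-q}\ge M ,
\]
so it improves by Lemma \ref{epsreg}. By induction $\omega_x(r)\le\Theta r^\gamma$ for all $r$. Thus $u\in C^{1,\gamma}(B_{r_0})$, and Proposition \ref{boot} applies again. In both cases $u$ has the regularity claimed in (b) near $0$. Conversely, a point near which $u$ is $C^2$ is not in $\Sigma$, since $\alpha<q$. This proves (a) and (b).

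For (c), let $x\in\Sigma\cap B_1$. Then $\Theta_x(2^{-J})\ge c_x2^{(\gamma-\alpha/q)J}$ for infinitely many $J$. From $r$ to $r/2$ the quantity $\max\{\Theta_x,1\}$ grows at most by the factor $2^\gamma$, and it grows only if $[r/2,r)$ contains a record. Let $\vartheta=\frac12(1-\frac\alpha{q\gamma})$. Let $\Sigma_J$ be the set of $x\in\Sigma\cap B_1$ for which at least $\vartheta J$ of the intervals $[2^{-j-1},2^{-j})$, $1\le j<J$, contain a record. We have shown that each point of $\Sigma\cap B_1$ lies in infinitely many $\Sigma_J$.

We conclude with the mean porosity argument of Koskela and Rohde \cite{KR}. Let $Q_i$ be those Whitney cubes of the complement of $\{\nabla u=0\}\cap\overline B_4$ that meet $B_2$, and let $f=\sum_i\mathbf 1_{LQ_i}$, with $L$ large depending on $n$ and $c_1$. If $\mathcal M$ is the maximal operator, then for $g\ge0$ and $m\ge2$,
\[
\int fg\le C\sum_i\int_{Q_i}\mathcal Mg\le Cm\|g\|_{L^{m/(m-1)}} .
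\]
So $\|f\|_{L^m}\le Cm$, and $|\{f>t\}|\le Ce^{-ct}$. By Lemma \ref{hole}, a record $r$ at $x\in\Sigma_J$ yields a cube $Q_i$ of size comparable to $r$ with $B_r(x)\subset LQ_i$. Hence $f\ge c\vartheta J$ in the $2^{-J}$-neighborhood of $\Sigma_J$. This neighborhood therefore has measure at most $C2^{-\eps_0J}$, with $\eps_0=\eps_0(n,s,p)\in(0,1)$, and $\Sigma_J$ is covered by $C2^{(n-\eps_0)J}$ balls of radius $2^{1-J}$. Summing over large $J$ gives $\mathcal H^d(\Sigma\cap B_1)=0$ for every $d>n-\eps_0$.
\end{proof}

The constants of Lemma \ref{flat} degenerate as $\alpha\to0$. For Theorem \ref{D} we use instead that the differentiated equation can be evaluated at contact points.

\begin{proof}[Proof of Theorem \ref{D}]
Let $\alpha\le\frac12$ and $v\in\cS_\rho(\Lambda,a)$, and let $e$ be a unit vector and $\zeta$ a smooth function. If $\partial_ev-\zeta$ attains its maximum over $B_{2\rho}$ at $x\in B_\rho$, then
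\begin{equation}\label{touch}
\partial_e(I_\rho v)(x)\le\int F'(D_zv(x))\,D_z\partial_ev(x)\,k_\rho\,dz .
\end{equation}
Indeed, $I_\rho v$ converges absolutely, so the equation holds pointwise. Make the maximum strict, replace $\partial_e$ by a difference quotient, and evaluate the differenced equation at a nearby maximum point. The integrands are at most $C|z|^{q+1}k_\rho$, so Fatou's lemma gives \eqref{touch}.

Now take $\gamma=2\alpha/q$. By \eqref{iter} it suffices to show that all admissible pairs improve when $\alpha$ and $r$ are small. Suppose that $u_j=a_j\cdot x+w_j$ are blow-ups with $\alpha_j\to0$, $r_j\to0$ and $\sup_{B_1}|\nabla w_j|>\frac12$. Since $\lambda_j\to0$, Lemma \ref{tail}(a) holds with uniform constants.

Take first $\rho=3$. For $y\in B_1$ and large $j$, the function $\partial_ew_j-5|x-y|^2$ attains its maximum over $B_6$ at a point of $B_2$, where $\partial_ew_j\ge\partial_ew_j(y)$. So \eqref{touch} gives $\mu_{3,j}\partial_ew_j(y)+\partial_e\ell_j\le CN_j$. This holds for all $e$ and $y$, and $\nabla w_j(0)=0$. Hence $\mu_{3,j}|\nabla w_j|\le CN_j$ in $B_1$, and $\mu_{3,j}/N_j$ is bounded.

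Along a subsequence $u_j/(1+|a_j|)$ converges locally uniformly to a function $v$, which is Lipschitz in $\R^n$ because $\gamma_j\to0$. By Fatou's lemma $\int_{|z|>3}|v|^q|z|^{-n-q}dz<\infty$, and so $v(z)=o(|z|)$ at infinity. In particular $a_j$ stays bounded. Replace $r_j$ by $L_jr_j$, where $L_j\to\infty$ slowly enough. The new blow-ups, still called $u_j$, have the following properties:
\begin{itemize}
\item $u_j\to0$ locally uniformly;
\item $|\nabla u_j|\le C_0$ in any fixed ball for large $j$, with $C_0$ independent of the ball;
\item $\partial_eu_j(y_j)\ge\frac15$ for some $y_j\in B_1$ and some unit vector $e=e_j$.
\end{itemize}

Fix $\rho\ge3$. The function $\partial_eu_j-3C_0|x-y_j|^2$ attains its maximum over $B_{2\rho}$ at some $x_j\in B_2$, and $m:=\partial_eu_j(x_j)\ge\frac15$. Write $I_\rho u_j=\mu_ju_j+b_j\cdot x+h_j$, where $|\nabla h_j|\le C\rho^{-1/2}$ in $B_2$. Test with $\nabla\phi$ as in \eqref{b}. The left side now tends to $0$, so $|b_j|\le o(1)(1+\mu_j)+C\rho^{-1/2}$. Consequently
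\begin{equation}\label{last}
\partial_e(I_\rho u_j)(x_j)\ge-C\rho^{-1/2}-o(1).
\end{equation}

In \eqref{touch}, the positive part of the integrand is at most $C_\rho|D_zu_j(x_j)|^q|z|k_\rho$, whose integral tends to $0$. For the negative part, let $t$ be the first positive number with $D_{te}u_j(x_j)=mt/2$. It exists and tends to $0$, because $u_j\to0$. For $z$ on the segment from $te/2$ to $te$ we have $D_zu_j(x_j)\ge mt/4$, and the mean of $\partial_eu_j(x_j+z)$ is at most $m/2$. By the Lipschitz bound, in a cylinder of radius $ct$ around this segment we still have $D_zu_j(x_j)\ge mt/8$, and the mean is at most $3m/4$. So the negative part has integral at least $ct^{-\alpha_j}\ge c$, with $c$ independent of $\rho$. For large $\rho$ this contradicts \eqref{last}.
\end{proof}

\end{document}
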